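\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{mdframed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\title{Streaming Euclidean Clustering in Less Space than a Coreset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
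We determine, up to polylogarithmic factors, how many bits are needed to preserve the Euclidean $(k,z)$-clustering cost of a data stream within a factor $1\pm\eps$ for all sets of $k$ centers, in every dimension $d$ above a constant multiple of $\log(1/\eps)$. The answer is polynomially smaller than the length of an encoded coreset.

For $k$-median and $k$-means on $n$ points of $[\Delta]^d$, our one-pass algorithm uses $O(kd\log\Delta+k\log n)+\tO(kd/\eps^2)$ bits. For large $k$, the last term was previously $\tO(kd/\eps^3)$ for $k$-median and $\tO(kd/\eps^4)$ for $k$-means. For $z>2$, our last term is $\tO(kd\min(\eps^{-z},k^{1-2/z}\eps^{-2}))$. The amortized update time is $O(d)$ once $n$ exceeds a fixed polynomial in $k$, $d$, $1/\eps$ and $\log\Delta$. For every $z$ and every $k\ge2$ we prove a matching space lower bound, which holds even offline.
\end{abstract}

\section{Introduction}
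An algorithm in the \emph{streaming model} reads its input once and keeps only a short summary of it. Its basic resources are the length of this summary and the time spent on each item. We study both for Euclidean clustering.

\paragraph{Clustering and data streams.}
The points $x_1,\ldots,x_n$ of a multiset $X$ arrive one at a time and lie in the grid $[\Delta]^d=\{1,\ldots,\Delta\}^d$. For a fixed exponent $z\ge1$, the $(k,z)$-clustering cost of a set $C\subset\R^d$ of at most $k$ centers is
\[\cost(X,C)=\sum_{i=1}^n\dist(x_i,C)^z,\qquad\text{where }\dist(x,C)=\min_{c\in C}\|x-c\|_2.\]
The cases $z=1$ and $z=2$ are $k$-median and $k$-means. We call such a set $C$ a \emph{query}. Following \cite{ZTHH24}, an \emph{$\eps$-sketch} of $X$ is a bit string from which a fixed decoder returns a value in $(1\pm\eps)\cost(X,C)$ for every query $C$ simultaneously.

\paragraph{Streaming algorithms and coresets.}
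The standard sketch is a \emph{$(1+\eps)$-strong coreset}: a weighted point set whose cost is within a factor $1\pm\eps$ of the cost of $X$ on every query. Up to polylogarithmic factors, the optimal number of input points in a coreset is now known to be
\[\Gamma=\min\left(k^{\frac{2z+2}{z+2}}\eps^{-2},\ k\eps^{-z-2}\right)\]
\cite{CSS21,CLSS22,HLW24,HHLX26}. A sequence of papers lowered the overhead of maintaining a coreset in a stream \cite{HM04,Che09,FL11,CWZ23}, and Cohen-Addad, Wang, Woodruff and Zhou \cite{CWWZ25} removed it; see also \cite{WWXZ26}. Their main theorem uses $\tO(dk/\min(\eps^4,\eps^{z+2}))$ words. With the best offline coreset, their method uses $O(kd\log(n\Delta))+\tO(d\Gamma)$ bits.

This is the length of an optimal coreset written out coordinate by coordinate. For arbitrary sketches, however, the best lower bound has main term $kd\min(\eps^{-2},d/\log d)$, by Zhu, Tian, Huang and Huang \cite{ZTHH24}. They asked whether coresets remain optimal for large $k$, and Huang, Li and Wu \cite{HLW24} asked whether $\Omega(kd\eps^{-z-2})$ bits are necessary.
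\begin{quote}
Is an encoded coreset the shortest summary of the clustering cost? If not, can the shortest summary be maintained in a stream?
\end{quote}

\paragraph{Update time.}
Reading a point takes time $\Theta(d)$. The algorithm of \cite{CWWZ25} has amortized update time $d\log(k)\cdot\polylog(\log(n\Delta))$.
\begin{quote}
Can an algorithm with optimal space process points as fast as it reads them?
\end{quote}

\subsection{Our Contributions}
We answer these questions with one algorithm, outlined in Figure~\ref{fig:outline}, and a matching lower bound. Let
\[T=T(k,\eps)=\begin{cases}\eps^{-2},&1\le z\le2,\\ \min\left(\eps^{-z},\ k^{1-2/z}\eps^{-2}\right),&z>2.\end{cases}\]
In this paper $\tO$ hides only factors $\polylog(kd/\eps)$, and nothing that depends on $n$ or $\Delta$.

\begin{figure}[!htb]
\begin{mdframed}
\begin{enumerate}
\item Store $O(k)$ input points exactly. They assign to every point a sampling rate that, up to a constant factor, only falls with time.
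\item Keep random projections of sampled points: many of low dimension and few of high dimension.
\item Estimate a cost by a telescoping sum over the dimensions.
\item Use one randomly shifted grid to recognize most points that will not change the memory.
\end{enumerate}
\end{mdframed}
\vspace{-0.15in}
\caption{Outline of the algorithm}\label{fig:outline}
\end{figure}

\paragraph{Clustering.}
Our main result is the following.
\begin{mdframed}
\begin{theorem}[Optimal space and update time]\label{thm:main}
Fix a rational $z\ge1$ and let $\eps\in(0,1/2)$. There is a one-pass algorithm that, given a stream of at most $n$ points of $[\Delta]^d$, has the following properties with probability at least $0.9$. It outputs an $\eps$-sketch for $(k,z)$-clustering, uses
\[O(kd\log\Delta+k\log n)+\tO(kd\,T)\]
bits of space, and runs in total time $O(nd)+\poly(k,d,1/\eps,\log(n\Delta))$. The decoder answers a query in time $\poly(k,d,1/\eps,\log(n\Delta))$.
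\end{theorem}
\end{mdframed}
In particular, the algorithm uses $\tO(dk/\min(\eps^2,\eps^z))$ words, independently of $n$ and $\Delta$. This is a factor $\eps^{-2}$ below the main theorem of \cite{CWWZ25}. Compared with the sharper bound $\tO(d\Gamma)$, the saving for large $k$ is a factor $\eps^{-\min(z,2)}$. So the questions of \cite{ZTHH24} and \cite{HLW24} have negative answers. For $k$-median and $k$-means, an offline saving can also be had by projecting to $O(k/\eps^2)$ dimensions \cite{FSS13,SW18}, but only when $d$ is much larger than $k/\eps^2$. Theorem~\ref{thm:main} has no condition on $d$.

The amortized update time is $O(d)$ once $n$ exceeds a fixed polynomial in $k$, $d$, $1/\eps$ and $\log\Delta$. The amortization in \cite{CWWZ25} likewise charges its slow operations to a long stream.

\paragraph{Lower bound.}
The space bound cannot be improved, even with unrestricted access to $X$.
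\begin{mdframed}
\begin{theorem}[Space lower bound]\label{thm:lower}
For every $z\ge1$ there is a constant $c$ such that the following holds. Let $k\ge2$, $\eps\in(0,1/2)$, $d\ge c\log(1/\eps)$, $\Delta\ge ckd/\eps$ and $n\ge kT$. Any method that produces, with probability at least $2/3$, an $\eps$-sketch of any given set of at most $n$ points of $[\Delta]^d$ needs
\[\Omega\left(kd\log\Delta+\frac{kd\,T}{\log^c(1/\eps)}\right)\text{ bits.}\]
\end{theorem}
\end{mdframed}
If $n\le\Delta^{O(d)}$, which is automatic for distinct points, the term $k\log n$ in Theorem~\ref{thm:main} is absorbed. In the range of Theorem~\ref{thm:lower}, the streaming and offline space complexities are then both $\Theta(kd\log\Delta)+\tilde\Theta(kdT)$. Figure~\ref{fig:table} compares the bounds for $k$-means.

\begin{figure}[!htb]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}\hline
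Result & Bits of memory & Amortized update time\\\hline\hline
\cite{CWZ23} & $\tO(kd/\eps^4)\cdot\log n\cdot\polylog(\log n)$ & exponential\\\hline
\cite{CWWZ25} & $O(kd\log n)+\tO(kd/\eps^4)$ & $d\log(k)\cdot\polylog(\log n)$\\\hline
Theorem~\ref{thm:main} & $O(kd\log n)+\tO(kd/\eps^2)$ & $O(d)$\\\hline\hline
\cite{ZTHH24} & $\Omega(kd\log n+kd\min(\eps^{-2},d/\log d))$ & \\\hline
Theorem~\ref{thm:lower} & $\Omega(kd\log n)+\tilde\Omega(kd/\eps^2)$ & \\\hline
\end{tabular}
\caption{Bounds for $k$-means when $k\ge\eps^{-4}$, $\Delta=n^{\Theta(1)}$ and $n$ is large. The first two algorithms store an encoded coreset, and ours stores a sketch of a different kind.}\label{fig:table}
\end{figure}

\paragraph{Explicit coresets.}
Our sketch is not a list of weighted points. When such a list is wanted, we can offer two things.
\begin{corollary}\label{cor:coreset}
Each of the following holds with probability at least $0.9$.
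\begin{enumerate}
\item A $(1+O(\eps))$-strong coreset of $\tO(\Gamma)$ weighted grid points can be recovered from the output of Theorem~\ref{thm:main} by exhaustive search.
\item Suppose $X$ has at least $2k$ distinct points. With the running time of Theorem~\ref{thm:main} and $O(kd\log\Delta+k\log n)+\tO(k)$ bits, one can emit, as they arrive, $\poly(k,d,1/\eps,\log(n\Delta))$ weighted input points that form a $(1+O(\eps))$-strong coreset.
\end{enumerate}
\end{corollary}
The second part does the job of the two sampling stages that determine the update time of \cite{CWWZ25}, in amortized time $O(d)$. The search in the first part takes exponential time and more space than the pass itself. We do not know whether an explicit coreset can be decoded efficiently from a summary of optimal length. We also do not determine the space complexity for $d=o(\log(1/\eps))$.

\subsection{Technical Overview}
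\subsubsection{Optimal Space}
\paragraph{One query at a time.}
Given $O(k)$ centers of nearly optimal cost, there are only $2^{\tO(kd)}$ essentially different queries. It is therefore enough to answer one fixed query with $\tO(T)$ additional bits, and to take the median of $\tO(kd)$ repetitions. As is usual in coreset analysis \cite{CSS21,HHLX26}, we subtract from the cost of each point the cost of a nearby stored center and estimate the sum of the differences by sampling. This takes $\tO(T)$ samples. The same variance bound explains why Hu, Huang, Li and Xu \cite{HHLX26} obtain $kDT$ as the optimal number of coreset \emph{points} in doubling dimension $D$. We need to spend only polylogarithmically many \emph{bits} per sample.

\paragraph{Multilevel projections.}
For a fixed query, a sample can be replaced by a random projection to $\tO(\eps^{-2})$ dimensions. For $k$-means this gives back $kd/\eps^4$ bits. To save the factor $\eps^{-2}$ we use the multilevel Monte Carlo method of Heinrich and Giles \cite{Hei01,Gil08}. Let $h_j$ be the cost of a point as estimated from $\tO(4^j)$ dimensions. The second moment of $h_j-h_{j-1}$ is proportional to $4^{-j}$, so $\tO(4^{-j}T)$ samples suffice to estimate the sum of these differences. Each $j$ then costs $\tO(T)$ bits, and the differences telescope.

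\paragraph{Rates that only fall.}
A discarded point cannot be sampled later, so sampling probabilities must not grow when the stored centers change. Probabilities proportional to the cost in the current solution can grow. We use instead an estimate of the Mettu--Plaxton radius \cite{MP03}. After normalization this radius is monotone, and its sum is governed by the facility location cost \cite{BCIS05}. We maintain the estimate with random priorities, in a variant of Meyerson's algorithm \cite{Mey01} with the doubling rule of \cite{COP03}. The variant stores $O(k)$ points rather than $O(k\log n)$. All other vectors are stored as rounded offsets from these points, as in \cite{ZTHH24,CWWZ25}.

\subsubsection{Fast Update Time}
We follow \cite{CWWZ25} in placing a crude filter before a slower algorithm. Our filter is a single hash table lookup. It skips a point only after certifying that the point would leave the memory unchanged, so it plays no part in the correctness proof.

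\subsubsection{Lower Bound}
We combine three known ideas. Far-apart clusters, a few of which are queried from a large distance, come from \cite{HLW24,HHLX26}. Pairs of opposite centers come from \cite{ZTHH24}. The use of the Fourier spectrum of a matrix indexed by the hypercube comes from \cite{LWW21}. Each of our points has a short address and $\Omega(d)$ free bits. The derivative of the cost along a curve of queries reveals signed sums of the free bits, with signs given by a well-conditioned majority matrix. Polynomial approximation shows that a sketch must approximately determine this derivative.

\subsection{Preliminaries}
Logarithms are binary, $\|\cdot\|$ is the Euclidean norm, and $\OPT$ is the least cost of a query. We write $a\lesssim b$ for $a=O(b)$ and $a\asymp b$ for $a=\Theta(b)$, with constants depending only on $z$. A number is \emph{dyadic} if it equals $2^j$ for an integer $j$. We often use $(a+b)^z\le2^z\max(a,b)^z$.

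We work on a RAM with words of $\Theta(\log(nkd\Delta/\eps))$ bits, and stored randomness counts towards space. Since $z$ is rational, the comparisons made during the stream can be done exactly. We describe the decoder in real arithmetic, for which $O(1)$ words of precision suffice. The proofs are written for exactly $n$ points; for a shorter stream only the index of the last step changes.

Let $N$ be the least power of two with $N\ge N_0\cdot kd\log(2n\Delta)/\eps$, and put
\[L=\log N,\qquad\eta=\eps/L^3,\qquad\lambda=\lceil\log n\rceil.\]
Here $N_0=N_0(z)$ is a large constant, chosen after all other constants.

\paragraph{Inputs with few distinct points.}
Alongside the main algorithm we keep the distinct points and their multiplicities in a hash table, until $2k$ distinct points have appeared. This takes $O(kd\log\Delta+k\log n)$ bits and expected time $O(d)$ per point. If the table never fills, it describes $X$ exactly. Otherwise, since a center is at distance less than $1/2$ from at most one grid point,
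\begin{equation}\label{eq:opt}
\OPT\ge2^{-z}k.
\end{equation}
We assume \eqref{eq:opt} in Sections \ref{sec:anchors}--\ref{sec:time}.

\paragraph{Bounded queries.}
All grid points are within $\sqrt d\Delta$ of the origin. Let $D=\dist(0,C)$. If $D\ge\sqrt d\Delta/\eta$, then any weighted set of grid points with total weight $W$ has cost $(1\pm\eta)^zWD^z$. Otherwise, centers of norm above $3\sqrt d\Delta/\eta$ serve no grid point and can be dropped. So it suffices to consider \emph{bounded} queries, whose centers have norm at most $3\sqrt d\Delta/\eta$.

\begin{fact}\label{fact:test}
There is an explicit set $\mathcal G$ of queries with $\log|\mathcal G|\lesssim kd(\log(n\Delta)+L)$ and the following property. Suppose $X$ satisfies \eqref{eq:opt}, and $Y$ is a weighted set of grid points with total weight $(1\pm O(\eps))n$ and $\cost(Y,C)=(1\pm O(\eps))\cost(X,C)$ for all $C\in\mathcal G$. Then $Y$ is a $(1+O(\eps))$-strong coreset of $X$.
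\end{fact}
\begin{proof}
Round the bounded queries to the grid of spacing $\eta/(nd)$. By Minkowski's inequality, rounding changes $\cost(X,C)^{1/z}$ and $\cost(Y,C)^{1/z}$ by $O(\eta)\lesssim\eta\,\OPT^{1/z}$.
\end{proof}

We use the following form of the Johnson--Lindenstrauss lemma. For a matrix $S$, let $\bar S$ be $S$ divided by the square root of its number of rows.
\begin{theorem}[{\cite[Theorem 2.2]{CW09}}]\label{thm:jl}
Let $S$ have a sufficiently large multiple of $\sigma^{-2}\log(1/\delta)$ rows, and let its entries be $\Theta(\log(1/\delta))$-wise independent uniform signs. For any fixed $u,v\in\R^d$, with probability at least $1-\delta$,
\[|\langle\bar Su,\bar Sv\rangle-\langle u,v\rangle|\le\sigma\|u\|\|v\|.\]
\end{theorem}
We always take $\delta=N^{-20}$ and $N^{-2}\le\sigma\le1/2$, and call $S$ a \emph{projection of accuracy $\sigma$}. It has $O(L/\sigma^2)$ rows, and its entries are computed from a seed of $O(L^2)$ bits.

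Finally, $\mathcal D_b$ denotes the distribution on $\{1,1/2,\ldots,2^{-b}\}$ under which a value at most $2^{-j}$ has probability $2^{-j}$, for $j=0,\ldots,b$.

\section{Anchors and Sampling Rates}\label{sec:anchors}
This section describes the $O(k)$ points that are stored exactly and the sampling rates that they define.

\subsection{The Data Structure}
Each point $x_t$ receives an independent \emph{priority} $U_t\sim\mathcal D_\lambda$. We maintain a dyadic number $f$ and a set $A$ of at most $K=101k$ stream points, called \emph{anchors}. We write $U_a$ for the priority of an anchor $a$. Each anchor also holds a list of at most $L$ priorities. Two anchors \emph{conflict} if
\[\|a-a'\|^z\le f\cdot\max(U_a,U_{a'}).\]
The \emph{rate} $q(x)$ of $x\in\R^d$ is the least dyadic $s\le1$ such that the lists of the anchors $a$ with $\|x-a\|^z\le fs$ together contain at least $L$ entries that are at most $s$. If there is no such $s$, then $q(x)=1$. Note that $q(x)\ge2^{-\lambda}$. A subscript $t$ denotes the state after step $t$ of Algorithm~\ref{alg:anchors}, and $\bar q_t=q_t(x_t)$ is the rate of $x_t$ just after it arrives.

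\begin{algorithm}[!htb]
\caption{Maintaining the anchors}\label{alg:anchors}
\begin{algorithmic}[1]
\State $A\gets\emptyset$, $f\gets1$
\For{$t=1,\ldots,n$}
\If{$U_t\le q(x_t)$}\Comment{$t$ is \emph{active}; otherwise $t$ is \emph{passive}}
\State Add $x_t$ to $A$ with the list $(U_t)$, and call \textsc{Prune}
\While{$|A|>K$}
\State $f\gets2f$, and call \textsc{Prune}
\EndWhile
\EndIf
\EndFor
\Procedure{Prune}{}
\For{$a\in A$ by increasing priority, older anchors first among ties}
\If{$a$ conflicts with an anchor $a'$ that was scanned earlier and kept}
\State Delete $a$, merge its list into the list of $a'$, and keep the $L$ smallest entries
\EndIf
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

All pairs conflict once $f\ge2n(\sqrt d\Delta)^z$, so $f$ has at most $N$ possible values. For an active $j\le t$, let $a_t(j)\in A_t$ be the anchor reached from $x_j$ by following the merges. An entry is dropped only from a list that keeps $L$ entries no larger than it. Hence the condition on $s$ in the definition of $q_t(x)$ says exactly that at least $L$ active $j\le t$ have $U_j\le s$ and $\|x-a_t(j)\|^z\le f_ts$.

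We first show that merges do not carry a point far.
\begin{lemma}\label{lem:drift}
For every active $j\le t$, we have $U_{a_t(j)}\le U_j$ and $\|x_j-a_t(j)\|^z\lesssim f_tU_j$.
\end{lemma}
\begin{proof}
Label each merge on the way from $x_j$ to $a_t(j)$ by $(f',U')$, where $f'$ is the value of $f$ at that moment and $U'$ is the priority of the deleted anchor. The merge covers a distance of at most $(f'U')^{1/z}$. Along the way $f'$ never decreases and $U'$ never increases.

An anchor that survives a call to \textsc{Prune} can be deleted later, at the same value of $f$, only in favor of a newly arrived point. That point has strictly smaller priority, since ties favor older anchors. So no label occurs more than twice, and the total distance is at most
\[2\sum_{r,r'\ge0}\left(2^{-r}f_t\cdot2^{-r'}U_j\right)^{1/z}\lesssim(f_tU_j)^{1/z}.\qedhere\]
\end{proof}

It follows that, up to constant factors, the rates do not depend on the history of the merges.
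\begin{lemma}\label{lem:rates}
There is a constant $c_1\ge1$ such that the following hold for all $x\in\R^d$ and all $t$.
\begin{enumerate}
\item[(i)] If $q_t(x)=s<1$, then at least $L$ active $j\le t$ have $U_j\le s$ and $\|x-x_j\|^z\le c_1f_ts$. Also, some $a\in A_t$ has $U_a\le s$, $\|x-a\|^z\le f_ts$ and $q_t(a)\le2^{z+1}s$.
\item[(ii)] If $s>0$ and at least $L$ indices $j\le t$ have $U_j\le s$ and $\|x-x_j\|^z\le f_ts$, then $q_t(x)\lesssim s$.
\item[(iii)] For $t'\le t$, we have $q_t(x)\lesssim q_{t'}(x)$.
\item[(iv)] For $i\le t$, we have $\dist(x_i,A_t)^z\le c_1f_tU_i$. Also, some $a\in A_t$ satisfies
\[\max\left(U_a,\ q_t(a),\ \|x_i-a\|^z/f_t\right)\lesssim q_t(x_i).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first claim follows from Lemma~\ref{lem:drift} and the triangle inequality. For the second, let $a$ be any anchor that contributes to the count defining $q_t(x)$. All contributing anchors lie within $2(f_ts)^{1/z}$ of $a$.

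(ii) If the $L$ indices are active, Lemma~\ref{lem:drift} gives $\|x-a_t(j)\|^z\lesssim f_ts$ for each of them, which suffices. If one of them, $j$, is passive, then $q_{j-1}(x_j)<U_j\le s$. By (i), at least $L$ active $j'<j$ have $U_{j'}\le s$ and $\|x_j-x_{j'}\|^z\lesssim f_ts$. Then $\|x-x_{j'}\|^z\lesssim f_ts$, and the active case applies with a constant multiple of $s$.

(iii) This is trivial if $q_{t'}(x)=1$. Otherwise apply (i) at time $t'$ and (ii) at time $t$, using $f_{t'}\le f_t$.

(iv) For active $i$, the first claim is Lemma~\ref{lem:drift}. For passive $i$, part (i) gives an active $j<i$ with $U_j\le U_i$ and $\|x_i-x_j\|^z\lesssim f_tU_i$, and we use $a_t(j)$. The second claim follows from the first if $q_t(x_i)=1$, and from (i) otherwise.
\end{proof}

\subsection{Bounding the Rates}
We next show that $f$ does not become too large.
\begin{lemma}\label{lem:fupper}
With probability at least $0.99$, we have $kf_n\lesssim\OPT$.
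\end{lemma}
\begin{proof}
Let $C^*$ be optimal and let $\phi=2^z\OPT/k$, so that $\phi\ge1$ by \eqref{eq:opt}. Call $i$ \emph{far} if $U_i<2^z\dist(x_i,C^*)^z/\phi$. The expected number of far indices is at most $k$, so with probability $0.99$ there are at most $100k$. If $i$ and $j$ are not far and have the same nearest center in $C^*$, then $\|x_i-x_j\|^z\le\phi\max(U_i,U_j)$. Thus, when $f\ge\phi$, a set without conflicts has at most $100k+k=K$ elements and $f$ is not doubled. Hence $f_n\le2\phi$.
\end{proof}

To show that $f$ is never too small, we use the facility location cost
\[F(t,f)=\min_B\Big(|B|+\frac1f\sum_{i\le t}\dist(x_i,B)^z\Big),\]
where $B$ ranges over nonempty finite subsets of $\R^d$. It is nondecreasing in $t$.
\begin{lemma}\label{lem:flower}
There is $K'\lesssim k+L$ such that, with probability at least $1-N^{-2}$, we have $F(t,f_t)\le K'$ for all $t$.
\end{lemma}
\begin{proof}
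Fix $t$ and a value $f$, and let $c=2^zc_1$. We reveal $U_1,\ldots,U_t$ while building a set $P$, initially empty. For $s=2^{-\lambda},\ldots,1/2,1$ in turn, and for each $i\le t$ whose priority is still unknown, reveal whether $U_i=s$. Call this step a \emph{trial} if $\dist(x_i,P)^z>cfs$ beforehand, where the distance to the empty set is infinite. If the step is a trial and $U_i=s$, add $x_i$ to $P$.

Let $\Sigma$ be the sum of $s$ over all trials. Given the past, a trial adds a point with probability at least $s/2$. Since $1-s/4\le e^{-s/4}$, the quantity $2^{-|P|}e^{\Sigma/4}$ is a supermartingale. So with probability at least $1-N^{-3}$, the final values satisfy $\Sigma\le3|P|+9L$.

For the final $P$, put $\delta_i=\dist(x_i,P)^z/(cf)$. By construction $\delta_i\le U_i$. Hence $i$ had a trial at every dyadic $s$ with $2^{-\lambda}\le s<\delta_i$. If $\delta_i>2^{-\lambda}$, the largest such $s$ is at least $\delta_i/2$. Therefore $\sum_{i\le t}\delta_i\le2\Sigma+1$.

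Now suppose $f_t\le f$. By Lemma~\ref{lem:rates}(iv), each $x_i\in P$ is within $(c_1fU_i)^{1/z}$ of an anchor in $A_t$. If a point $x_j$ added earlier had the same anchor, then $U_j\le U_i$ would give $\|x_i-x_j\|^z\le cfU_i$, and $x_i$ would not have been added. So $|P|\le K$. We conclude that, with probability at least $1-N^{-3}$,
\[f_t\le f\quad\text{implies}\quad F(t,f)\le K':=K+c(6K+18L+1).\]
For each of the at most $N$ possible values of $f$, apply this to the first $t$ with $F(t,f)>K'$, if there is one. The algorithm's parameter exceeds $f$ at that time and at all later times.
\end{proof}

We can now prove the three properties of the rates that the sketch needs.
\begin{lemma}\label{lem:good}
With probability at least $0.98$, the following hold.
\begin{enumerate}
\item[(a)] For every $t$, we have $\sum_{i\le t}q_t(x_i)\lesssim kL^2$.
\item[(b)] The sums $\sum_tq_{t-1}(x_t)$ and $\sum_t\bar q_t$ and the number of active steps are each at most $N^3$.
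\item[(c)] For every $x\in X$, the closed ball $\mathcal B(x)$ of radius $3(c_1f_nq_n(x))^{1/z}$ around $x$ contains at least $1/q_n(x)$ points of $X$, counted with multiplicity.
\end{enumerate}
\end{lemma}
\begin{proof}
For each possible $f$, let $t_f$ be the last $t$ with $F(t,f)\le K'$, and fix a set $B$ attaining $F(t_f,f)$. For $i\le t_f$ let $\delta_i=\dist(x_i,B)^z/f$. Partition $[t_f]$ into clusters $I_b$ by nearest center $b\in B$, and let $\delta(b)=\sum_{i\in I_b}\delta_i$. These objects are not random, and $|B|+\sum_b\delta(b)\le K'$. By Lemma~\ref{lem:flower}, we may assume that $t\le t_f$ whenever $f_t=f$.

(a) Let $m\le|I_b|$ be a power of two. At least half of the first $m$ indices $j\in I_b$ have $\delta_j\le2\delta(b)/m$. If $64L/m<1$, the expected number of these with $U_j\le64L/m$ is at least $16L$. By the Chernoff bound there are at least $L$ of them, except with probability $N^{-7}$. Take a union bound over the at most $N^3$ triples $(f,b,m)$. Then Lemma~\ref{lem:rates}(ii), or the bound $q_t\le1$ when $m\le64L$, gives
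\begin{equation}\label{eq:rate}
q_t(x_i)\lesssim\delta_i+\frac{L+\delta(b)}{|I_b\cap[t]|}\qquad\text{if }f_t=f,\ i\in I_b\text{ and }I_b\cap[t]\ne\emptyset.
\end{equation}
The sum of \eqref{eq:rate} over $i\le t$ is $O(K'L)=O(kL^2)$.

(b) Consider the steps $t$ with $f_{t-1}=f$. At most one of them changes $f$, and at most $K'$ are the first of their cluster. For the others, apply \eqref{eq:rate} at time $t-1$ with $i=t$. The resulting harmonic sums show that these steps contribute $O(K'L\log(2n))$ to $\sum_tq_{t-1}(x_t)$. Summing over $f$ bounds the whole sum by a fixed number $H\lesssim N^2L^2$. By Lemma~\ref{lem:rates}(iii), also $\sum_t\bar q_t\lesssim H$.

Given the past, step $t$ is active with probability $q_{t-1}(x_t)$. So the expected number of active steps $t$ with $\sum_{t'\le t}q_{t'-1}(x_{t'})\le H$ is at most $H$. With probability $0.99$ their number is at most $100H\le N^3$.

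(c) Fix $f$ with $t_f=n$ and a dyadic $s\in[2^{-\lambda},1)$, and let $r=(c_1fs)^{1/z}$. Call $j$ \emph{sparse} if fewer than $1/s$ points of $X$ lie within $2r$ of $x_j$. At most $K'/s$ points are farther than $r$ from $B$, and fewer than $1/s$ sparse points lie within $r$ of any one center of $B$. So there are at most $2K'/s$ sparse indices.

For a sparse $j$, the probability that $x_j$ and $L-1$ other points within $2r$ of it all have priority at most $s$ is at most $s/(L-1)!$. The sum over $f$, $s$ and sparse $j$ is at most $2K'N^2/(L-1)!\le1/N$. Suppose that none of these events occurs, and let $f_n=f$ and $q_n(x)=s<1$. By Lemma~\ref{lem:rates}(i), there are $L$ points of priority at most $s$ within $r$ of $x$. None of them is sparse, so at least $1/s$ points lie within $3r$ of $x$. If $q_n(x)=1$, the point $x$ itself suffices.
\end{proof}

\section{Space-Optimal Clustering in the Streaming Model}\label{sec:sketch}
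In this section we fix priorities for which the conclusions of Lemmas \ref{lem:fupper} and \ref{lem:good} hold. This fixes the whole run of Algorithm~\ref{alg:anchors}. All other randomness is independent of the priorities.

\subsection{Maintaining the Sketch}
\paragraph{Slots.}
Let $J=\lceil\log(1/\eta)\rceil$, $T'=T(k,\eta)$ and $R=kdL^2$. The sketch consists of independent samples of the stream, which we call \emph{slots}. There are $m_0=\lceil kL^2/\eta^2\rceil$ slots of level $0$. There are also $R$ \emph{repetitions}, each of which has $m_j=\lceil4^{-j}T'\rceil$ slots of level $j$ for every $j\in[J]$. The total number of slots is $M\le N^3$.

A slot of level $j\ge1$ has its own projection of accuracy $2^{-j}$. If $j\ge2$, it also has one of accuracy $2^{-(j-1)}$. All slots share one further projection $\Pi$ of accuracy $1/2$.

\paragraph{Records.}
For each index $i$ and slot $\omega$, draw $V_{i,\omega}\sim\mathcal D_{\lambda+2L}$ independently. After step $i$ of Algorithm~\ref{alg:anchors}, create a \emph{record} of $i$ in $\omega$ if $kV_{i,\omega}\le\bar q_i$. At time $t$ the record holds the exponents of $V_{i,\omega}$ and $\bar q_i$. For $S=\Pi$ and for each projection $S$ of the slot, it also holds the vector $[Sx_i]$, which is $Sx_i$ with each entry rounded down to a multiple of
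\[g_{i,t}=\text{the largest dyadic number that is at most }N^{-2}\left(f_t\bar q_i/N^3\right)^{1/z}.\]
The step $g_{i,t}$ is dyadic and nondecreasing in $t$, so each rounded vector is determined exactly by the previous one.

We store $[Sx_i]$ as a pointer to an anchor $a$ together with the integer vector $\lfloor Sx_i/g_{i,t}\rfloor-\lfloor Sa/g_{i,t}\rfloor$. Initially $a$ minimizes $\max(U_a,\|x_i-a\|^z/f_i)$, and this minimum is $O(\bar q_i)$ by Lemma~\ref{lem:rates}(iv). When $a$ is deleted, the pointer follows the merge and the difference is recomputed exactly. By Lemma~\ref{lem:drift} we always have $\|x_i-a\|^z\lesssim f_t\bar q_i$. Each stored entry therefore has magnitude $N^{O(1)}$ and takes $O(L)$ bits.

\paragraph{Removing records.}
A record gives an estimate of the distance from $x_i$ to any current anchor $a$. Namely, let $\tilde d_t(i,a)$ be $\|[\Pi x_i]-\Pi a\|$ divided by the square root of the number of rows of $\Pi$. Define
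\[r_t(i)=\max\left(q_t(x_i),\ \bar q_i/N^3\right),\]
and let $\tilde r_t(i)$ be the same quantity computed with $\tilde d_t(i,a)$ in place of $\|x_i-a\|$. After each active step $t$, we remove every record with $i<t$ and $kV_{i,\omega}>\tilde r_t(i)$. By Lemmas \ref{lem:rates}(iii) and \ref{lem:good},
\begin{equation}\label{eq:r}
r_t(i)\lesssim r_{t'}(i)\quad\text{for }i\le t'\le t,\qquad\text{and}\qquad\sum_{i\le t}r_t(i)\lesssim kL^2.
\end{equation}

Call $i$ \emph{faithful} if $\bar\Pi$ preserves $\|x_i-x_j\|$ within a factor $2$ for every active $j$. Rounding changes $\tilde d_t(i,a)$ by at most $g_{i,t}$. So for faithful $i$, every $a\in A_t$ and every $s\ge\bar q_i/N^3$,
\begin{equation}\label{eq:faithful}
\min\big(\|x_i-a\|,\tilde d_t(i,a)\big)\le(f_ts)^{1/z}\quad\text{implies}\quad\max\big(\|x_i-a\|,\tilde d_t(i,a)\big)\le4(f_ts)^{1/z}.
\end{equation}
In particular $\tilde r_t(i)\asymp r_t(i)$ for faithful $i$. We can now bound the space.

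\begin{lemma}\label{lem:space}
With probability at least $1-1/N$, only faithful indices ever receive a record, and every slot holds $O(L^2)$ records at all times. In that case the slots occupy $kdT\cdot L^{O(1)}$ bits.
\end{lemma}
\begin{proof}
An index is unfaithful with probability at most $N^{3-20}$, independently of the variables $V$. So the expected number of records created for unfaithful indices is at most $N^{-17}M\sum_i\bar q_i\le N^{-11}$.

If there are none, every record present after step $t$ satisfies $kV_{i,\omega}\le c\,r_t(i)$ for a constant $c$. For fixed $\omega$ and $t$, the number of $i\le t$ satisfying this inequality is a sum of independent indicators, with mean $O(L^2)$ by \eqref{eq:r}. It is $O(L^2)$ except with probability $e^{-L^2}$. This number does not decrease at passive steps, so a union bound over $M$ slots and $N^3+1$ times suffices.

A slot of level $j$ then takes $O(4^jL^4)$ bits. Since $4^jm_j\le T'+4^J\le5T'$, the total is $O(L^4(m_0+RJT'))=kdT\cdot L^{O(1)}$.
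\end{proof}
The algorithm stops and reports failure if a slot exceeds this capacity.

\subsection{Answering Queries}
From now on we write $f=f_n$, $q=q_n$ and $A=A_n$. The decoder first selects anchors with disjoint balls, by the greedy rule of \cite{MP03}. It scans $A$ by increasing $q(a)$, and makes $a$ a \emph{hub} if the ball $\mathcal B(a)$ of Lemma~\ref{lem:good}(c) is disjoint from the balls of all earlier hubs. For each $i$ and for constants $c_2$ and $c_3$, define:
\begin{itemize}
\item $b_i$, the first hub $b$ minimizing $\max(q(b),\tilde d_n(i,b)^z/f)$;
\item $p_i$, the largest dyadic number that is at most $\tilde r_n(i)/(c_2k)$;
\item $\rho_i=(c_3kfp_i)^{1/z}$.
\end{itemize}
These can be computed from any record of $i$. For the analysis only, when $i$ is unfaithful we define them using the true distances in place of $\tilde d_n$. They depend on $\Pi$, but not on the variables $V$ or on the projections of the slots. Since $2^{-\lambda-2L}\le p_i\le1$, we have $\Pr[V_{i,\omega}\le p_i]=p_i$.

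\begin{lemma}\label{lem:hubs}
For suitable $c_2$ and $c_3$, every $i$ satisfies
\[kp_i\le\bar q_i,\qquad\|x_i-b_i\|\le\rho_i,\qquad g_{i,n}\le N^{-2}\rho_i,\qquad q(b_i)\lesssim kp_i,\]
and $\sum_i\rho_i^z\lesssim L^2\OPT$. If $i$ is faithful and $V_{i,\omega}\le p_i$, then $\omega$ holds a record of $i$ at the end of the stream.
\end{lemma}
\begin{proof}
We have $\tilde r_n(i)\asymp r_n(i)$ and $r_i(i)=\bar q_i$. By \eqref{eq:r}, a large $c_2$ ensures that $kp_i\le\bar q_i$, and for faithful $i$ also that $kp_i\le\tilde r_t(i)$ for all $t\ge i$. This proves the first and last claims.

By Lemma~\ref{lem:rates}(iv), some anchor $a$ has $\max(q(a),\|x_i-a\|^z/f)\lesssim q(x_i)$. The ball of $a$ meets the ball of a hub $b$ with $q(b)\le q(a)$, so $\max(q(b),\|x_i-b\|^z/f)\lesssim r_n(i)$. By \eqref{eq:faithful} the same bound holds for $b_i$. Since $r_n(i)\asymp kp_i$ and $r_n(i)\ge\bar q_i/N^3$, a large $c_3$ gives the other three inequalities. Finally $\sum_i\rho_i^z\lesssim f\sum_ir_n(i)\lesssim kfL^2\lesssim L^2\OPT$.
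\end{proof}

We now fix $\Pi$ as well, and analyze sums over \emph{all} $i$ with $V_{i,\omega}\le p_i$, without conditioning on the event of Lemma~\ref{lem:space}. When that event occurs, Lemma~\ref{lem:hubs} shows that these are exactly the sums that the decoder computes from its records.

Fix a query $C$ and write
\[\Psi=\cost(X,C),\qquad D_i=\dist(b_i,C),\qquad E_i=D_i+\rho_i,\qquad I=\{i:\rho_i\ge\eta E_i\}.\]
We will estimate $\sum_iD_i^z$ from the slots of level $0$, and $\sum_{i\in I}(\dist(x_i,C)^z-D_i^z)$ from the other slots. The next lemma is where $T$ enters.

\begin{lemma}\label{lem:variance}
We have
\[\sum_iE_i^z\lesssim L^2\Psi,\qquad\sum_{\text{hubs }b}\frac{\dist(b,C)^z}{q(b)}\lesssim\Psi,\qquad\sum_{i\in I}\frac{\rho_i^2E_i^{2z-2}}{p_i}\lesssim L^2\eta^2T'\Psi^2.\]
\end{lemma}
\begin{proof}
The first bound follows from $E_i\le\dist(x_i,C)+2\rho_i$ and Lemma~\ref{lem:hubs}.

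For the second, choose $1/q(b)$ points of $X$ in the ball of each hub $b$. Each chosen $x$ satisfies $\dist(b,C)^z\lesssim\dist(x,C)^z+fq(b)$. The balls are disjoint, so summing gives $O(\Psi+Kf)=O(\Psi)$.

The third sum equals $c_3kf\sum_{i\in I}E_i^z(E_i/\rho_i)^{z-2}$. If $z\le2$, then $(E_i/\rho_i)^{z-2}\le1=\eta^2T'$, and the claim follows from the first bound and $kf\lesssim\Psi$. Let $z>2$. The second bound gives $D_i^z\lesssim q(b_i)\Psi\lesssim\rho_i^z\Psi/f$, and so $(E_i/\rho_i)^z\lesssim\Psi/f$. Also $E_i/\rho_i\le1/\eta$ for $i\in I$. Using $kf\lesssim\Psi$ again, for $i\in I$ we get
\[kf\,(E_i/\rho_i)^{z-2}\lesssim\min\left(kf\eta^{2-z},\ k^{1-2/z}(kf)^{2/z}\Psi^{1-2/z}\right)\lesssim\eta^2T'\Psi.\]
The first bound completes the proof.
\end{proof}

Next we estimate the cost of one point from a projection $S$ of accuracy $2^{-j}$. Let $\hat y$ be $[Sx_i]-Sb_i$ divided by the square root of the number of rows of $S$. For $c\in C$, put $v=c-b_i$ and
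\[e_c=\begin{cases}\|\hat y-\bar Sv\|,&\|v\|\le2\rho_i,\\ \max\left(0,\ \|v\|^2+\|\hat y\|^2-2\langle\hat y,\bar Sv\rangle\right)^{1/2},&\|v\|>2\rho_i.\end{cases}\]
Move $\min_ce_c$ to the nearest point of the interval $[\max(0,D_i-\rho_i),E_i]$, and let $h_j(i)$ be the $z$-th power of the result. Also set $h_0(i)=D_i^z$. The distribution of $h_j(i)$ is the same in every slot that has a projection of accuracy $2^{-j}$.

\begin{lemma}\label{lem:point}
For $0\le j\le J$, we have $\E\left[(h_j(i)-\dist(x_i,C)^z)^2\right]\lesssim4^{-j}\rho_i^2E_i^{2z-2}$.
\end{lemma}
\begin{proof}
The interval contains $D_i$ and $\dist(x_i,C)$ and has length at most $2\rho_i$. The $z$-th power is $zE_i^{z-1}$-Lipschitz on it. So the error is always $O(\rho_iE_i^{z-1})$, which settles $j=0$.

Let $\sigma=2^{-j}\ge N^{-2}$ and $y=x_i-b_i$. Then $\|y\|\le\rho_i$ and $\|\hat y-\bar Sy\|\le g_{i,n}\le\sigma\rho_i$. Except with probability $4kN^{-20}\le\sigma^2$, the conclusion of Theorem~\ref{thm:jl} holds for the pairs $(y,y)$, $(y,v)$, $(v,v)$ and $(y-v,y-v)$, for all $c\in C$. Suppose it does.

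If $\|v\|\le2\rho_i$, then $|e_c-\|y-v\||\le\sigma\|y-v\|+\sigma\rho_i\le4\sigma\rho_i$. If $\|v\|>2\rho_i$, then $|e_c^2-\|y-v\|^2|\lesssim\sigma\rho_i\|v\|$, and dividing by $\|y-v\|\ge\|v\|/2$ gives $|e_c-\|y-v\||\lesssim\sigma\rho_i$. Since $y-v=x_i-c$, the error of $h_j(i)$ is $O(\sigma\rho_iE_i^{z-1})$.
\end{proof}

For a slot $\omega$ of level $j\ge1$, and for each repetition, define
\[Z_\omega=\sum_{i\in I:\ V_{i,\omega}\le p_i}\frac{h_j(i)-h_{j-1}(i)}{p_i},\qquad Z=\sum_{j=1}^J\frac1{m_j}\sum_{\omega\text{ of level }j}Z_\omega.\]
Here $Z_\omega$ uses the projections of $\omega$, and $Z$ uses the slots of that repetition.

\begin{lemma}\label{lem:one}
With probability at least $0.9$, we have $\left|Z-\left(\Psi-\sum_iD_i^z\right)\right|\le\eps\Psi/4$.
\end{lemma}
\begin{proof}
The expectations telescope, so $\E Z=\sum_{i\in I}(\E h_J(i)-D_i^z)$. For $i\in I$, Lemma~\ref{lem:point} gives $|\E h_J(i)-\dist(x_i,C)^z|\lesssim\eta E_i^z$. For $i\notin I$, we have $|\dist(x_i,C)^z-D_i^z|\le z\rho_iE_i^{z-1}\le z\eta E_i^z$. By Lemma~\ref{lem:variance}, the bias is $O(\eta L^2\Psi)=O(\eps\Psi/L)$.

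For a slot of level $j$, let $\xi_i=h_j(i)-h_{j-1}(i)$. The variables $V_{i,\omega}$ are independent of each other and of the projections. By Cauchy--Schwarz and Lemmas \ref{lem:variance} and \ref{lem:point},
\[\E Z_\omega^2\le\sum_{i\in I}\frac{\E\xi_i^2}{p_i}+\Big(\sum_{i\in I}\sqrt{\E\xi_i^2}\Big)^2\lesssim4^{-j}\left(L^2\eta^2T'+L^4\right)\Psi^2\lesssim4^{-j}L^4\eta^2T'\Psi^2.\]
The slots are independent and $m_j\ge4^{-j}T'$, so $\mathrm{Var}(Z)\lesssim JL^4\eta^2\Psi^2\lesssim\eps^2\Psi^2/L$. As $L$ is large, Chebyshev's inequality gives the claim.
\end{proof}

Let $W_b=|\{i:b_i=b\}|$, so that $\sum_iD_i^z=\sum_bW_b\dist(b,C)^z$. We estimate $W_b$ by
\[\widehat W_b=\frac1{m_0}\sum_{\omega\text{ of level }0}\ \sum_{i:\ b_i=b,\ V_{i,\omega}\le p_i}\frac1{p_i}.\]
Algorithm~\ref{alg:query} gives the full decoder. It remains to show that it is correct on all queries at once.

\begin{algorithm}[!htb]
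\caption{Answering a bounded query $C$}\label{alg:query}
\begin{algorithmic}[1]
\For{$c\in C$, with nearest anchor $a$}
\If{$\|c-a\|\le\eta/n$}
\State Replace $c$ by $a$
\Else
\State Round the entries of $c-a$ to multiples of the largest dyadic number $\le\eta\|c-a\|/\sqrt d$
\EndIf
\EndFor
\State Let $C'$ be the rounded query, and compute $Z$ for $C'$ in each of the $R$ repetitions
\State \Return $\sum_b\widehat W_b\dist(b,C')^z$ plus the median of the $R$ values of $Z$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:all}
With probability at least $1-1/N$, Algorithm~\ref{alg:query} returns a value in $(1\pm\eps)\cost(X,C)$ for every bounded query $C$.
\end{lemma}
\begin{proof}
For any $x$, rounding moves a center $c$ by at most $\eta(\|x-c\|+\dist(x,A)+1/n)$. Hence
\[|\dist(x,C')-\dist(x,C)|\le\eta\left(\dist(x,C)+\dist(x,A)+1/n\right).\]
We have $\sum_i\dist(x_i,A)^z\le\sum_i\rho_i^z\lesssim L^2\OPT$. Minkowski's inequality and \eqref{eq:opt} then give $\cost(X,C')=(1\pm O(\eps/L))\cost(X,C)$.

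A rounded center is specified by an anchor, one of $O(N)$ dyadic scales, and $d$ integers of magnitude $O(\sqrt d/\eta)$. So there are $2^{O(kdL)}$ rounded queries, and this set depends only on the priorities. For each of them, Lemma~\ref{lem:one} and the Chernoff bound show that the median has error at most $\eps\cost(X,C')/4$, except with probability $e^{-\Omega(R)}$. Since $R=kdL^2$, a union bound applies.

Finally, fix a hub $b$ and let $\mu=W_b+1/q(b)$. The variable $\widehat W_b$ has mean $W_b$. By Lemma~\ref{lem:hubs} it is a sum of independent nonnegative terms of size $O(k/(m_0q(b)))=O(k\mu/m_0)$. Bernstein's inequality gives $|\widehat W_b-W_b|\le\eta\mu$ except with probability $e^{-\Omega(L^2)}$. If this holds for all hubs, then Lemma~\ref{lem:variance} gives, for every $C'$,
\[\sum_b|\widehat W_b-W_b|\dist(b,C')^z\lesssim\eta L^2\cost(X,C')=\frac\eps L\cost(X,C').\]
The three errors add up to at most $\eps\cost(X,C)$.
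\end{proof}

\section{Fast Update Time}\label{sec:time}
A \emph{full update} performs one step of Algorithm~\ref{alg:anchors} and updates all slots. It takes time at most $Q$, for some $2\le Q\le N^{O(1)}$ that also covers the bookkeeping below. We show that few points need a full update.

\begin{lemma}\label{lem:time}
The algorithm can be simulated, up to total variation distance $0.01$, with $O(kd\log\Delta+k\log n+kL)$ additional bits. Whenever Lemma~\ref{lem:good}(b) holds, and outside an event of probability $0.01$, the simulation takes time $O(nd)+N^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\theta$ be the largest dyadic number that is at most $1/((M+1)Q)$, and let $\theta'=\theta(4dQ)^{-z}$. If $n\le1/\theta$, we give every point a full update. Assume $n>1/\theta$.

\emph{The grid.} Let $w$ be the largest power of two that is at most $\max\big(1,(f\theta)^{1/z}/(2\sqrt d)\big)$, and draw $\zeta$ uniformly from $\{0,\ldots,w-1\}$. The \emph{cell} of a grid point $x$ is the vector $\lfloor(x+\zeta\mathbf 1)/w\rfloor$. Two grid points in the same cell are within $\frac12(f\theta)^{1/z}$ of each other. Grid points $x$ and $a$ lie in different cells with probability at most
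\begin{equation}\label{eq:cut}
\|x-a\|_1/w\le4d\,\|x-a\|/(f\theta)^{1/z}.
\end{equation}
\emph{Mark} the cells of the anchors $a$ with $q(a)\le2^{-z}\theta$. We keep pointers to these anchors in a table indexed by a universal hash of the cell, so testing whether a point lies in a marked cell takes expected time $O(d)$. After each active step we rebuild the grid and the table with fresh randomness.

\emph{Skipping.} Suppose $x_t$ shares a cell with an anchor $a$ such that $q_{t-1}(a)\le2^{-z}\theta$. The anchors that contribute to $q_{t-1}(a)$ lie within $(f\theta)^{1/z}$ of $x_t$, so $q_{t-1}(x_t)\le\theta$. If also $U_t>\theta$ and $V_{t,\omega}>\theta$ for all $\omega$, then $t$ is passive and receives no record. We skip such points, and give all others a full update.

\emph{Random choices.} List the $n(M+1)$ variables $U_t$ and $V_{t,\omega}$ in order of $t$. Each is at most $\theta$ with probability exactly $\theta$, independently. We store only the position of the next one that is at most $\theta$. The gaps between these positions are geometric, and we generate them by inverting the distribution function with $O(\log(nN))$ bits of precision. This changes the law of the run by at most $0.01$. The actual values are drawn from their conditional distributions, and only during full updates. So a skipped point takes expected time $O(d)$.

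\emph{Counting full updates.} There are three kinds. First, some variable of step $t$ may be at most $\theta$, which has probability at most $(M+1)\theta\le1/Q$.

Second, $x_t$ may lie in an unmarked cell although $q_{t-1}(x_t)\le\theta'$. By Lemma~\ref{lem:rates}(i), there is then an anchor $a$ with $\|x_t-a\|^z\le f\theta'$ and $q_{t-1}(a)\le2^{z+1}\theta'\le2^{-z}\theta$. The shift is independent of the priorities, so by \eqref{eq:cut} this case has probability at most $1/Q$. These two kinds and all lookups take expected time $O(nd)$, and we apply Markov's inequality.

Third, we may have $q_{t-1}(x_t)>\theta'$. By Lemma~\ref{lem:good}(b), this happens at most $N^3/\theta'=N^{O(1)}$ times.
\end{proof}

We can now prove the upper bounds stated in the introduction.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Markov's inequality, the table of distinct points takes time $O(nd)$ with probability $0.99$. We combine this with Lemmas \ref{lem:fupper}, \ref{lem:good}, \ref{lem:space}, \ref{lem:all} and \ref{lem:time}. The failure probabilities add up to less than $0.1$. The bounds on space and time do not use \eqref{eq:opt}, and if \eqref{eq:opt} fails then $X$ is stored exactly. This gives correctness and the running time, and Algorithm~\ref{alg:query} takes time $N^{O(1)}$.

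The anchors take $O(kd\log\Delta)$ bits and their lists take $O(kL^2)$ bits. Products such as $Sa$ are computed one entry at a time in $O(1)$ words. So the total space is
\[O(kd\log\Delta+k\log n)+kdT\cdot L^{O(1)}.\]
If $\log(n\Delta)\le(kdT)^2$, then $L=O(\log(kd/\eps))$ and the last term is $\tO(kdT)$. Otherwise the last term is at most $\sqrt{\log(n\Delta)}\cdot\polylog(\log(n\Delta))=O(\log(n\Delta))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coreset}]
For the first part we may assume \eqref{eq:opt}. Search for a multiset $Y$ of $n$ grid points such that the decoder's answer lies in $(1\pm\eps)\cost(Y,C)$ for all $C\in\mathcal G$. One exists, namely $X$. By Fact~\ref{fact:test}, any such $Y$ is a $(1+O(\eps))$-strong coreset of $X$. Reduce $Y$ to $\tO(\Gamma)$ weighted points by the offline constructions of \cite{CLSS22,HLW24}.

For the second part, run Algorithm~\ref{alg:anchors} with $M=N^3$ variables $V_{i,\omega}$ per point and no records. Emit $x_i$ with weight $|\{\omega:V_{i,\omega}\le\bar q_i\}|/(M\bar q_i)$ if this is positive. The proof of Lemma~\ref{lem:time} applies unchanged. By Lemma~\ref{lem:good}(b) and Markov's inequality, at most $100N^6$ points are emitted with probability $0.99$.

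Fix a query $C$. Summing the triangle inequality over $1/q_n(x_i)$ points of $\mathcal B(x_i)$ gives
\[\frac{\dist(x_i,C)^z}{\bar q_i}\lesssim\frac{\dist(x_i,C)^z}{q_n(x_i)}\lesssim\cost(X,C)+f_n\lesssim\cost(X,C).\]
Given the priorities, the cost of the emitted set is thus a sum of independent terms of size $O(\cost(X,C)/M)$, with mean $\cost(X,C)$. Likewise, its total weight is a sum of independent terms of size at most $2n/M$, with mean $n$. Each sum is within a factor $1\pm\eps$ of its mean except with probability $e^{-\Omega(\eps^2N^3)}$. A union bound over $\mathcal G$ and Fact~\ref{fact:test} finish the proof.
\end{proof}

\section{Space Lower Bound}
This section proves Theorem~\ref{thm:lower}, and its notation is independent of the preceding sections. It suffices to construct a family of $2^s$ point sets, no two of which admit a common valid answer to every query. Indeed, some fixing of the random bits succeeds on two thirds of the family, and these sets need distinct sketches, so $\Omega(s)$ bits are required.

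The term $kd\log\Delta$ appears in \cite{ZTHH24}. A set of $k$ distinct points is determined by its query of cost zero, and $\log\binom{\Delta^d}{k}\gtrsim kd\log\Delta$. This also proves the theorem when $\eps$ exceeds any fixed constant, so from now on $\eps$ is small.

\subsection{The Hard Instances}
We start with the matrix through which queries will read the data.
\begin{lemma}\label{lem:maj}
Let $m=2h+1$ and $H=\{u\in\{\pm1\}^m:u_1=1\}$. Every singular value of the matrix $\mathbf M=(\sgn\langle w,u\rangle)_{w,u\in H}$ is at least $2^h/m^2$.
\end{lemma}
\begin{proof}
The characters of odd degree, restricted to $H$, form an orthogonal eigenbasis of $\mathbf M$. The eigenvalues are $2^{m-1}$ times the Fourier coefficients of the majority function. By \cite[Theorem 5.19]{OD14}, an eigenvalue of degree $2i+1$ has absolute value $\binom{2h}{h}\binom hi/\binom{2h}{2i}$. This is $1$ if $h=0$. Otherwise let $\chi\le1$ be the binary entropy of $i/h$, and use $\binom{2h}h\ge4^h/m$, $\binom hi\ge2^{h\chi}/m$ and $\binom{2h}{2i}\le2^{2h\chi}$.
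\end{proof}

Let $\ell=\log(1/\eps)$ and $\eps_1=\eps\ell^{z+6}\le1$. If $z\le2$, let $G=1$. If $z>2$, let $G$ be the largest power of two that is at most $\min((k+1)/3,\eps_1^{-z})$. Put $g=\log G$ and $\tau=G^{1/z}\le1/\eps_1$. Let $B=4^h$ be the largest power of four that is at most $(\eps_1\tau)^{-2}$, and take $m$ and $H$ as in Lemma~\ref{lem:maj}, so that $|H|=B$. Finally, set
\[\kappa=\left\lfloor\frac k{3G-1}\right\rfloor\ge1,\qquad\nu=1+g+m\lesssim\ell,\qquad d'=d-\nu\ge\frac d2,\qquad\beta=\lceil\sqrt{d'}\rceil,\qquad\mu=\lceil2\tau\sqrt\nu\rceil.\]

An instance has $\kappa G$ \emph{clusters}, each consisting of $G$ \emph{groups} of $B$ points. Its points are
\[(\mu i,\ \alpha,\ u,\ v_{i,\alpha,u}/\beta)\in\R^d,\qquad i\in[\kappa G],\quad\alpha\in\{\pm1\}^g,\quad u\in H,\]
where the vectors $v_{i,\alpha,u}\in\{\pm1\}^{d'}$ are free. After scaling by $\beta$ and translating, the points lie in $[\Delta]^d$, because $\beta\mu k\lesssim kd/\eps$. Since $k/6\le\kappa G\le k$, the number of points $n'=\kappa G^2B$ satisfies
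\[n'\le kT(k,\eps_1)\le n\qquad\text{and}\qquad n'\gtrsim kT(k,\eps_1)\ge kT/\ell^{O(1)}.\]
By the Gilbert--Varshamov bound, there is a family of $2^{\Omega(n'd')}$ instances in which any two differ in at least a quarter of their $n'd'$ free signs.

\subsection{Separating Two Instances}
\begin{lemma}\label{lem:separate}
For any two instances $X\ne X'$ of the family, some query $C$ has
\[|\cost(X,C)-\cost(X',C)|>\eps\left(\cost(X,C)+\cost(X',C)\right).\]
\end{lemma}
\begin{proof}
\emph{Choosing directions.} Call the $\kappa$ clusters in which $X$ and $X'$ differ in the most signs \emph{tested}. Consider a group $(i,\alpha)$ of a tested cluster, and let $\pi$ be the fraction of its signs that differ. The matrix $\mathbf W$ with rows $v_{i,\alpha,u}-v'_{i,\alpha,u}$, for $u\in H$, has $\|\mathbf W\|_F=2\sqrt{\pi Bd'}\ge\pi\beta\sqrt B$. By Lemma~\ref{lem:maj}, $\|\mathbf M\mathbf W\|_F\ge\sqrt B\,\|\mathbf W\|_F/m^2$, so some row of $\mathbf M\mathbf W$ has norm at least $\|\mathbf W\|_F/m^2$. Thus there are $w_{i,\alpha}\in H$ and a unit vector $\xi_{i,\alpha}\in\R^{d'}$ with
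\begin{equation}\label{eq:signal}
\frac1\beta\sum_{u\in H}\sgn\langle w_{i,\alpha},u\rangle\cdot\langle v_{i,\alpha,u}-v'_{i,\alpha,u},\xi_{i,\alpha}\rangle\ge\frac{\pi\sqrt B}{m^2}.
\end{equation}
The average of $\pi$ over the $\kappa G$ tested groups is at least $1/4$.

\emph{A curve of queries.} Let $\gamma_0=\tau/(8\nu)$. For $\gamma\in[0,\gamma_0]$, the query $C_\gamma$ has the center $(\mu i,0,0,0)$ for each untested cluster $i$. For each tested group it has the two centers
\[(\mu i,\ \tau\alpha,\ 0,\ 0)\pm\gamma\,(0,\ 0,\ w_{i,\alpha},\ \xi_{i,\alpha}).\]
These are at most $\kappa G-\kappa+2\kappa G\le k$ centers.

Within a tested cluster, all centers have the same norm, so the nearest one to a point is the one with the largest inner product. A center of another group loses at least $2\tau$ in the second block of coordinates and gains at most $\gamma(m+1)<2\tau$ in the last two. So the point $(i,\alpha,u)$ prefers a center of its own group. Its squared distance to that center is
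\begin{equation}\label{eq:square}
E+(m+1)\gamma^2-2\gamma s,\qquad\text{where }E=(\tau-1)^2g+m+\frac{d'}{\beta^2},\quad s=\left|\langle w,u\rangle+\frac{\langle v,\xi\rangle}\beta\right|\le\nu,
\end{equation}
with the subscripts of $w$, $\xi$ and $v$ omitted. We have $\tau^2/2\le E\le\nu\tau^2$, using that $\tau=1$ when $g=0$. Since $m$ is odd, $|\langle w,u\rangle|\ge1\ge|\langle v,\xi\rangle|/\beta$. Therefore
\begin{equation}\label{eq:linear}
s=|\langle w,u\rangle|+\sgn\langle w,u\rangle\cdot\langle v,\xi\rangle/\beta.
\end{equation}

For complex $\gamma$ with $|\gamma|\le\gamma_0$, the expression in \eqref{eq:square} differs from $E$ by at most $\tau^2/3$. So it has positive real part and modulus at most $2\nu\tau^2<\mu^2$. Untested points have squared distance at most $\nu$ from their center. Hence, for real $\gamma\in[0,\gamma_0]$, every point is served within its own cluster, and the untested points have the same cost in $X$ and $X'$.

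\emph{The derivative is large.} Let $\Phi(\gamma)=\cost(X,C_\gamma)-\cost(X',C_\gamma)$. Then $\Phi'(0)=-zE^{z/2-1}\sum(s-s')$, where the sum is over the tested points and $s'$ is the value of $s$ in $X'$. By \eqref{eq:signal} and \eqref{eq:linear}, and since $\tau^z=G$,
\begin{equation}\label{eq:large}
|\Phi'(0)|\gtrsim\frac{\tau^{z-2}}{\sqrt\nu}\cdot\frac{\kappa G\sqrt B}{m^2}\gtrsim\frac{n'}{\ell^{5/2}\tau^2\sqrt B}\ge\frac{\eps_1n'}{\ell^{5/2}\tau}.
\end{equation}

\emph{Close costs force a small derivative.} Let $\Lambda=n'(2\nu)^{z/2}$. There are $n'/G$ tested points, and the $(z/2)$-th power of \eqref{eq:square} has modulus at most $(2\nu)^{z/2}G$. So $\Phi$ extends analytically to the disc $|\gamma|\le\gamma_0$, where $|\Phi|\le2\Lambda$. Also, both costs are at most $2\Lambda$ on $[0,\gamma_0]$.

Suppose the lemma fails. Then $|\Phi|\le4\eps\Lambda$ on $[0,\gamma_0]$. Let $P$ be the Taylor polynomial of $\Phi$ at $0$ of degree $\lceil\ell\rceil$. Cauchy's estimates give $|\Phi-P|\le2\Lambda\cdot2^{-\lceil\ell\rceil}\le2\eps\Lambda$ on $[0,\gamma_0/2]$, so $|P|\le6\eps\Lambda$ there. By Markov's inequality for polynomials, a polynomial of degree $r$ that is bounded by $1$ on an interval of length $a$ has derivative at most $2r^2/a$ on it. Thus
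\[|\Phi'(0)|=|P'(0)|\le\frac{24\lceil\ell\rceil^2\eps\Lambda}{\gamma_0}\lesssim\frac{\ell^{3+z/2}\eps n'}\tau.\]
Together with \eqref{eq:large}, this gives $\eps_1\lesssim\eps\ell^{(z+11)/2}$. For small $\eps$ this contradicts $\eps_1=\eps\ell^{z+6}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
On the query of Lemma~\ref{lem:separate}, no value is a $(1\pm\eps)$-approximation of both costs. So sketches for the family need $\Omega(n'd')=\Omega(kdT/\ell^{O(1)})$ bits. Taking the larger of this bound and $\Omega(kd\log\Delta)$ proves the theorem.
\end{proof}

\end{document}
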